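\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{wilkie}{Wilkie's Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nrmks}[thm]{Remarks}
\newtheorem{expl}[thm]{Example}
\newtheorem*{exone}{Example 1}
\newtheorem*{extwo}{Example 2}
\newtheorem*{conventions}{Conventions}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\ir}{int}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
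\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\into}{\longrightarrow}

\title[The theorem of the complement]{The theorem of the complement without smoothness or uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03C64; Secondary 14P10, 58A17}
\keywords{O-minimal structures, theorem of the complement, uniform finiteness, Hausdorff limits}

\begin{document}

\begin{abstract}
  We prove that an expansion of the real field by continuous functions is o-minimal as soon as every existentially definable subset of $\RR$ is finite or has interior. The same holds for expansions by closed topological submanifolds of Euclidean spaces, where only positive existential formulas need to be tested. The definable sets are then the projections of Hausdorff limits of existential families. This removes both differentiability and uniformity from the hypotheses of Wilkie's theorem of the complement, and it reduces the remaining hypothesis to subsets of the line. As a corollary, we characterize the o-minimal expansions of the real field that can be amalgamated.
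\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the step from a finiteness theorem for solution sets of equations to o-minimality. The model case is that of pfaffian functions. Khovanskii \cite{kho} bounds the number of connected components of a set given by pfaffian equations and inequalities, and his bound passes to projections. O-minimality asks for much more: projections and complements may be alternated any number of times, and the number of components of a set does not control that of its complement.

There are two ways to take this step. The first is to prove that the complement of a projection is again a projection. This was done by Gabrielov \cite{gab:compl} for restricted analytic functions, by Wilkie \cite{wil:exp} for the exponential function, and by Lion and Speissegger \cite{ls:nested} for nested Rolle leaves over an o-minimal structure with analytic cell decomposition. Each of these proofs relies on analyticity. The second way, proposed by Charbonnel \cite{cha}, is to admit limits and to derive o-minimality from the finiteness theorem itself. For smooth functions, this was achieved in \cite[Theorem 1.9]{wil:compl}:

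\begin{wilkie}
  An expansion of the real field by total $C^\infty$-functions is o-minimal if, for every quantifier-free definable set $A$, the number of components of $A \cap X$ is bounded as $X$ ranges over the affine subspaces.
\end{wilkie}

Related arguments of Lion and Rolin \cite{lr} led to Speissegger's pfaffian closure \cite{spe}. Wilkie's Theorem has effective and non-archimedean versions \cite{bs,fs}, and it remains a standard test for o-minimality; see \cite{fu} for a recent use. Its proof needs \textit{smoothness}, because the boundary of a projection is located by means of critical points. It needs \textit{uniformity}, because finiteness has to survive the passage to a limit. Karpinski and Macintyre \cite{km} replace the $C^\infty$-functions by defining functions of class $C^N$, one for every $N$. Lion \cite{lion} derives uniformity from finiteness for algebras of $C^\infty$-functions that are closed under differentiation. All of these criteria use derivatives of arbitrarily high order.

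We show here that neither smoothness nor uniformity is needed, and that finiteness only has to be checked on the line. The statement requires some terminology.

By a \textbf{manifold} of dimension $m$ we mean a nonempty set $M \subseteq \RR^n$ that is locally homeomorphic to $\RR^m$ in the induced topology. No differentiability or local flatness is assumed. A family $\M$ of manifolds, in various spaces $\RR^n$, is \textbf{stratified} if the frontier $\cl M \setminus M$ of each $M \in \M$ is a finite, possibly empty, union of members of $\M$ of dimension less than $\dim M$. We denote by $\RR_\M$ the expansion of the real field by all members of $\M$.

\begin{exone}
  Every family of manifolds that are closed in their ambient spaces is stratified. In particular, so is every family of graphs of continuous functions $\RR^n \into \RR$. The family of all cells of an o-minimal expansion of the real field is stratified, and so is any union of stratified families.
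\end{exone}

A \textbf{positive structure} is a collection $\E$ of $\sigma$-compact subsets of the spaces $\RR^n$ that contains all semialgebraic sets and is closed under finite unions, finite intersections, cartesian products, permutations of coordinates and coordinate projections. We consider the following condition on $\E$:
\begin{itemize}
\item[(F)] every subset of $\RR$ in $\E$ is finite or has nonempty interior.
\end{itemize}
We write $\E(\M)$ for the smallest positive structure containing $\M$. A \textbf{limit over $\M$} is the limit of a convergent sequence of fibers $A_{t_1}, A_{t_2}, \dots$ of a single set $A \in \E(\M)$; convergence is defined in the conventions below.

\begin{mainthm}
  Let $\M$ be a stratified family of manifolds, and assume that $\E(\M)$ satisfies {\rm (F)}. Then
  \begin{enumerate}
  \item $\RR_\M$ is o-minimal;
  \item the sets definable in $\RR_\M$ are exactly the projections of limits over $\M$. In particular, the complement of such a projection is again such a projection.
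  \end{enumerate}
\end{mainthm}

Condition (F) is clearly necessary for o-minimality. For functions, the theorem takes the following form.

\begin{corone}
  Let $\R$ be an expansion of the real field by continuous functions $\RR^n \into \RR$, for various $n$. The following are equivalent:
  \begin{enumerate}
  \item $\R$ is o-minimal;
  \item every quantifier-free definable set has finitely many components;
  \item every existentially definable subset of $\,\RR$ is finite or has nonempty interior.
  \end{enumerate}
\end{corone}

To our knowledge, the implication from (2) to (1) was not known for continuous functions even with the uniform bounds of Wilkie's Theorem. That (3) yields such bounds is an existential counterpart of the uniform finiteness theorem of Knight, Pillay and Steinhorn \cite{kps}, whose hypothesis concerns all definable subsets of the line.

Rolin, Speissegger and Wilkie \cite{rsw} found two o-minimal expansions of the real field with no common o-minimal expansion. Such a failure is always visible in a single intersection:

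\begin{cortwo}
  O-minimal expansions $\R_1, \dots, \R_k$ of the real field have a common o-minimal expansion if and only if $A_1 \cap \cdots \cap A_k$ has finitely many components whenever $n \in \NN$ and $A_i \subseteq \RR^n$ is definable in $\R_i$ for each $i$.
\end{cortwo}

\begin{extwo}
  Let $\R$ be an o-minimal expansion of the real field. Let $\M$ consist of the cells of $\R$ and the Rolle leaves of definable nested distributions on the spaces $\RR^n$, in the sense of \cite{ls:nested}. These leaves are closed, so $\M$ is stratified. By the Khovanskii theory of \cite[Section 3]{ls:nested}, every set in $\E(\M)$ has finitely many components. So $\RR_\M$ is o-minimal, and by iteration we recover the o-minimality of the pfaffian closure \cite{spe}. Apart from finiteness, this uses only that a Rolle leaf is a closed topological submanifold.
\end{extwo}

To describe the proof, we put $\E := \E(\M)$. We call a set \textbf{thin} if it belongs to $\E$ and has empty interior, and we call an arbitrary set \textbf{walled} if its boundary is contained in a thin set. Walled sets need not belong to $\E$, but they have the advantage of being closed under complements. We establish the following statements.
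\begin{itemize}
\item[(a)] The projection of a walled set is approximated by the fibers of another walled set (Proposition \ref{projection}).
\item[(b)] A thin set cannot contain the boundaries of infinitely many disjoint, nonempty open sets (Proposition \ref{chambers}).
\item[(c)] The number of times a vertical line enters and leaves a given walled set is bounded (Proposition \ref{uniform}).
\item[(d)] The distance function of each $M \in \M$ is approximated by the fibers of a walled set (Proposition \ref{manifold_distance}).
\end{itemize}

The main new point is (a). We replace the vertical tangents of a boundary by its vertical \textit{chords} of length $w$, where $w$ is a new variable. Having such a chord is a positive existential condition. A lemma of plane topology, akin to the chord theorem of Hopf \cite{hopf}, shows that a fiber cannot be deformed from a large one to an empty one without acquiring such a chord.

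The same construction converts small open sets with boundary in a given thin set into small positive elements of one thin subset of $\RR$. Since the latter is finite, this leads to (b). We deduce (c) from (b) by expressing the number of crossings as a winding number. Statement (d) uses the degree modulo $2$, and it is the only one that depends on the hypotheses on $\M$. Example \ref{counterexample} shows that these hypotheses cannot be omitted. Once (a)--(d) are available, we finish with a cell decomposition modeled on that of \cite{wil:compl}, from which we also take the idea of approximating with auxiliary parameters.

We do not claim that $\RR_\M$ is model complete in the language of $\M$. We also leave open whether uniform bounds on the number of components, in all dimensions, imply o-minimality for expansions by arbitrary closed sets.

\begin{conventions}
  ``Definable'' means ``definable with real parameters'', and ``component'' means ``connected component''. We use the norm $|x| := \max_i |x_i|$ on $\RR^n$, and a \textbf{box} is a product of nonempty, bounded open intervals. The space $\RR^0$ is a point. For $A \subseteq \RR^n$, we write $\cl A$, $\ir A$, $\bd A := \cl A \setminus \ir A$ and $\fr A := \cl A \setminus A$ for its closure, interior, boundary and frontier. If $A \ne \emptyset$, then $d_A(x)$ is the distance from $x$ to $A$. We put $\diam \emptyset := 0$. The projection on the first $n$ coordinates is $\Pi_n$, and $A_x := \{y:\ (x,y) \in A\}$. The graph of $f$ is $\gr f$.

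  A manifold is locally compact. Hence it is locally closed and $\sigma$-compact, and its frontier is closed. A positive structure is closed under taking fibers, and under images and preimages by maps whose graphs belong to it.

  A property holds for \textbf{generic} $x \in \RR^n$ if it holds outside a meager set. A $\sigma$-compact set is meager if and only if it has empty interior. By the Kuratowski--Ulam theorem \cite[Theorem 8.41]{kec}, a $\sigma$-compact set $A \subseteq \RR^{n+k}$ is meager if and only if $A_x$ is meager for generic $x \in \RR^n$.

  A sequence of sets $A_i \subseteq \RR^n$ \textbf{converges} to a closed set $Z \subseteq \RR^n$ if $\cl A_i \cup \{\infty\}$ tends to $Z \cup \{\infty\}$ in the Hausdorff metric of the sphere $\RR^n \cup \{\infty\}$. Every sequence has a convergent subsequence.
\end{conventions}

\section{Preliminaries} \label{prelim}

In Sections \ref{prelim}--\ref{cells}, we fix a positive structure $\E$ satisfying (F). A set is \textbf{thin} if it belongs to $\E$ and has empty interior. Finite unions of thin sets are thin. The category arguments of this section are of a familiar kind; compare \cite{cha} and Miller and Speissegger \cite{ms}. We give the proofs because complements are not available in $\E$.

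\begin{lemma} \label{fibers}
  A set $A \subseteq \RR^{n+k}$ in $\E$ is thin if and only if $A_x$ is thin for generic $x \in \RR^n$. If $k=1$, this holds if and only if $A_x$ is finite for generic $x$.
\end{lemma}

\begin{proof}
  Combine the Kuratowski--Ulam theorem with (F).
\end{proof}

\begin{lemma} \label{nowhere_dense}
  Every thin set is nowhere dense.
\end{lemma}

\begin{proof}
  We use induction on the dimension of the ambient space, the case of $\RR$ being (F). Suppose that a thin set $A \subseteq \RR^{n+1}$ is dense in a box $U \times I$. For every open interval $J \subseteq I$ with rational endpoints, the set $P_J := \Pi_n(A \cap (U \times J))$ belongs to $\E$ and is dense in $U$. By the inductive hypothesis, its intersection with any box in $U$ has interior. So $\ir P_J$ is dense in $U$. Hence a generic $x \in U$ lies in every $P_J$, and then $A_x$ is infinite. This contradicts Lemma \ref{fibers}.
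\end{proof}

\begin{lemma} \label{manifolds}
  Let $M \subseteq \RR^n$ be a manifold of dimension $m$ that belongs to $\E$.
  \begin{enumerate}
  \item If $l > m$, the image of $M$ under any coordinate projection $\RR^n \into \RR^l$ is thin.
  \item If $\pi:\RR^n \into \RR^m$ is a coordinate projection, then $M \cap \pi^{-1}(v)$ is finite for generic $v$.
  \item The points of $M$ at which some coordinate projection $M \into \RR^m$ is a local homeomorphism are dense in $M$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $d$ be maximal such that the image of $M$ under some coordinate projection to $\RR^d$ has interior. We may assume that this projection is $\Pi_d$. For $j>d$, the projection of $M$ on the coordinates $1, \dots, d, j$ is thin. So by Lemma \ref{fibers}, the fiber $M_x$ is finite for generic $x \in \RR^d$.

  Thus $M_x$ is finite and nonempty for a nonmeager set of $x$. Since $M$ is locally closed, for each such $x$ there are rational boxes $U \ni x$ and $V \subseteq \RR^{n-d}$ such that $K := M \cap (\cl U \times \cl V)$ is compact and $K_x$ consists of one point, which lies in $V$. One pair $(U,V)$ serves for a nonmeager set $X$ of points $x$, and $X$ is dense in some box $U' \subseteq U$. The set
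  \[ Y := \{x \in U':\ K_x \text{ has at least two points or meets } \bd V\} \]
  belongs to $\E$ and is disjoint from $X$, so it is thin. By Lemma \ref{nowhere_dense}, we may shrink $U'$ so that $Y$ is empty. As $\Pi_d(K)$ is closed, it contains $U'$. Hence $M \cap (U' \times V)$ is the graph of a map $U' \into V$, and this map is continuous because $K$ is compact.

  So $\Pi_d$ maps an open subset of $M$ homeomorphically onto $U'$, and $d=m$ by invariance of dimension. This proves (1), and (2) follows from (1) as in the first paragraph. For (3), apply the argument to $M \cap B$, for every box $B$ that meets $M$.
\end{proof}

\section{Chords} \label{chords}

In this section, we construct a substitute for the projection of a walled set. We start with the topological lemma that takes the place of Rolle's theorem. Put $H := \RR \times [0,\infty)$ and $e := (1,0)$, and write $\bd_H$ for the boundary relative to $H$.

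\begin{lemma} \label{chord}
  Let $L \subseteq H$ be compact, and assume that $L$ contains a closed segment $I \subseteq \RR \times \{0\}$ of length $1$. Then there is a $z \in \bd_H L$ such that $z+e \in \bd_H L$.
\end{lemma}

\begin{proof}
  Let $\eta>0$, and tile $H$ by the closed squares of a grid of mesh $\eta$. Call a square black if it meets $L$, and white otherwise. Let $G$ be the finite graph formed by the edges common to a black and a white square. A black square adjacent to such an edge meets both $L$ and $H \setminus L$, so it meets $\bd_H L$. Hence every point of $G$ is within distance $\eta$ of $\bd_H L$.

  The vertices of $G$ off the line $\RR \times \{0\}$ have even degree. Those on the line have degree $1$, and they are the points where the color changes in the bottom row of squares. None of them lies in $I$, and an odd number of them lie to the right of $I$. So some component of $G$ has an odd number of vertices on the line to the right of $I$. The total number of vertices of odd degree in this component is even, so it also has a vertex on the line to the left of $I$.

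  Therefore $G$ contains an arc $\gamma$ from $(a,0)$ to $(b,0)$ with $b-a>1$. Since $a < a+1 < b < b+1$, the endpoints of the arcs $\gamma$ and $\gamma+e$ alternate along the edge of $H$. By the Jordan curve theorem, the two arcs meet. This gives a point $z_\eta$ such that both $z_\eta$ and $z_\eta+e$ are within distance $\eta$ of the compact set $\bd_H L$. Take for $z$ a limit point of $z_\eta$ as $\eta \to 0$.
\end{proof}

\begin{df}
  A \textbf{wall} of a set $W \subseteq \RR^n$ is a thin set containing $\bd W$. We call $W$ \textbf{walled} if it has a wall.
\end{df}

The walled subsets of $\RR^n$ form a boolean algebra that contains all semialgebraic sets. If $W$ is walled, then so are $\cl W$ and $W \times \RR$. So is $\theta(W)$, for every semialgebraic homeomorphism $\theta$ from $\RR^n$ onto an open set $U \subseteq \RR^n$: if $\Gamma$ is a wall of $W$, then $\theta(\Gamma) \cup \bd U$ is a wall of $\theta(W)$.

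For $\Gamma \subseteq \RR^{n+1}$, we put
\[ \Delta(\Gamma) := \{(x,w) \in \RR^n \times (0,\infty):\ (x,s), (x,s+w) \in \Gamma \text{ for some } s\} \]
and $\Gamma' := \Delta(\Gamma) \cup (\RR^n \times \{0\})$. If $\Gamma_x$ is finite, then so is $\Gamma'_x$. Hence $\Gamma'$ is thin whenever $\Gamma$ is, by Lemma \ref{fibers}. If $\Gamma$ is closed and contained in $\RR^n \times [-R,R]$ for some $R$, then $\Delta(\Gamma)$ is closed in $\RR^n \times (0,\infty)$.

\begin{lemma} \label{one_variable}
  Let $K \subseteq \RR^n \times [-R,R]$ be closed, with wall $\Gamma$. Then there is a closed set $K^\dagger \subseteq \Pi_n(K) \times [0,2R]$, with wall $\Gamma'$, such that for all $x \in \RR^n$ and $w>0$:
  \begin{enumerate}
  \item if $K_x$ contains a closed interval of length $w$, then $(x,w) \in K^\dagger$;
  \item if $(x,w) \in K^\dagger$, then $\diam K_x \ge w$.
  \end{enumerate}
\end{lemma}

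\begin{proof}
  Put $\Omega := \RR^n \times (0,\infty)$, $\Delta := \Delta(\bd K)$ and
  \[ E := \{(x,w) \in \Omega:\ \diam K_x < w\}. \]
  The set $E$ is disjoint from $\Delta$. It is connected, because it is stable under increasing $w$ and contains $\RR^n \times (2R,\infty)$. Let $O$ be the component of the open set $\Omega \setminus \Delta$ that contains $E$, and put $K^\dagger := \cl(\Omega \setminus O)$. Then $K^\dagger \cap \Omega = \Omega \setminus O$, which gives (2). Since $\Pi_n(K)$ is closed, (2) implies that $K^\dagger \subseteq \Pi_n(K) \times [0,2R]$. Moreover, $\Omega \cap \bd K^\dagger \subseteq \Delta$, so $\Gamma'$ is a wall of $K^\dagger$.

  Suppose that (1) fails at $(x,w)$, so that $(x,w) \in O$. Choose a path $\tau \mapsto (x(\tau),w(\tau))$, $\tau \in [0,1]$, in $O$ from $(x,w)$ to a point of $E$, and put
  \[ L := \{(s,\tau) \in \RR \times [0,1]:\ (x(\tau), w(\tau)s) \in K\}. \]
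  This set is compact and contains a segment of length $1$ in $\RR \times \{0\}$. By Lemma \ref{chord}, there are points $(s,\tau)$ and $(s+1,\tau)$ in $\bd_H L \subseteq L$. The path ends in $E$, so $\tau<1$. Both points are therefore limits of points of $(\RR \times [0,1]) \setminus L$. It follows that $(x(\tau),w(\tau)s)$ and $(x(\tau),w(\tau)s+w(\tau))$ lie in $\bd K$. So the path meets $\Delta$, a contradiction.
\end{proof}

\begin{prop} \label{projection}
  Let $k \ge 1$, and let $\Gamma \subseteq \RR^{n+k}$ be thin. Then there is a thin set $\Gamma^* \subseteq \RR^{n+k}$ with the following property. For every $R>0$ and every closed set $K \subseteq \RR^n \times [-R,R]^k$ with wall $\Gamma$, there is a closed set $K^*$ with wall $\Gamma^*$ such that for all $x \in \RR^n$ and $w \in (0,\infty)^k$:
  \begin{enumerate}
  \item if $K_x$ contains a translate of $[0,w_1] \times \cdots \times [0,w_k]$, then $(x,w) \in K^*$;
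  \item if $(x,w) \in K^*$, then $K_x$ contains two points whose last coordinates differ by at least $w_k$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Write $(x,u_1, \dots, u_k)$ for the coordinates, and put $K^k := K$. For $j = k, \dots, 1$, apply Lemma \ref{one_variable} to $K^j$ with respect to the coordinate $u_j$, which is bounded on $K^j$. This gives a closed set $K^{j-1}$ in the coordinates $(x,u_1, \dots, u_{j-1},w_j, \dots, w_k)$. Put $K^* := K^0$. The resulting wall $\Gamma^*$ depends only on $\Gamma$.

  If $K_x$ contains $\prod_{i \le k} [a_i,a_i+w_i]$, then descending induction on $j$ shows that $K^j_x$ contains $\prod_{i \le j} [a_i,a_i+w_i] \times \{(w_{j+1}, \dots, w_k)\}$. This proves (1). If $(x,w) \in K^0$, then Lemma \ref{one_variable}(2) successively provides $u_1, \dots, u_{k-1}$ such that $(x,u_1, \dots, u_{k-1},w_k) \in K^{k-1}$. One more application gives (2).
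\end{proof}

\section{Uniform finiteness} \label{uniformity}

We now derive uniform bounds from (F). It is essential here that the set $\Gamma^*$ above does not depend on $K$.

\begin{prop} \label{chambers}
  Let $\Gamma \subseteq \RR^n$ be thin. Then every family of pairwise disjoint, nonempty open subsets of $\,\RR^n$ with boundaries contained in $\Gamma$ is finite.
\end{prop}

\begin{proof}
  We use induction on $n$; there is nothing to prove for $n=0$. Let $n>0$, and suppose that $W_1, W_2, \dots$ is an infinite such family. After applying a semialgebraic homeomorphism $\RR^n \into (0,1)^n$ and adding the boundary of the cube to $\Gamma$, we may assume that $W_j \subseteq (0,1)^n$. Replacing each $W_j$ by one of its components, we may also assume that it is connected.

  Apply Proposition \ref{projection}, with $0$ and $n$ in place of $n$ and $k$, to $\Gamma$ and the sets $K_j := \cl W_j$. The map $(c,\delta) \mapsto (\delta c,\delta)$ is a semialgebraic homeomorphism of $(0,\infty)^{n-1} \times (0,\infty)$ onto itself. So by Lemma \ref{fibers}, there is a $c$ such that $(\delta c,\delta) \in \Gamma^*$ for only finitely many $\delta>0$. Choose $r>0$ such that the segment
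  \[ S := \{(\delta c,\delta):\ 0<\delta \le r\} \]
  is disjoint from $\Gamma^*$.

  Fix $j$. Since $K_j$ has interior, $(\delta c,\delta) \in K_j^*$ for all small $\delta$. Since $S$ is connected and disjoint from $\bd K_j^*$, it follows that $(rc,r) \in K_j^*$. By Proposition \ref{projection}(2), the projection of $W_j$ on the last coordinate is a subinterval of $(0,1)$ of length at least $r$.

  Infinitely many of these intervals contain a common open interval. By Lemma \ref{fibers}, it contains a point $y$ such that $\{x \in \RR^{n-1}:\ (x,y) \in \Gamma\}$ is thin. This set contains the boundaries of the pairwise disjoint open sets $\{x:\ (x,y) \in W_j\}$, infinitely many of which are nonempty. This contradicts the inductive hypothesis.
\end{proof}

\begin{prop} \label{uniform}
  Let $W \subseteq \RR^{n+1}$ be walled. Then there is an $N \in \NN$ with the following property: if $x \in \RR^n$ and $y_0 < \cdots < y_l$ are such that the points $(x,y_i)$ lie alternately in $\ir W$ and outside $\cl W$, then $l \le N$.
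\end{prop}

\begin{proof}
  After a semialgebraic change of the last coordinate, we may assume that $\emptyset \ne W \subseteq \RR^n \times (0,1)$. Let $\Gamma$ be a wall of $W$. The continuous function $\rho := d_{\RR^{n+1} \setminus W} - d_W$ is positive on $\ir W$, zero on $\bd W$ and negative outside $\cl W$. Let $O$ be the open set $(\RR^n \times (0,\infty)) \setminus \Delta(\bd W)$. For $(x,w) \in O$, the path
  \[ s \mapsto \big(\rho(x,s), \rho(x,s+w)\big), \qquad -w-1 \le s \le 2, \]
  avoids the origin of $\RR^2$, and its endpoints lie in the quadrant $(-\infty,0)^2$. Close it up by a segment, and let $\chi(x,w)$ be the winding number of the resulting loop around the origin.

  The function $\chi:O \into \ZZ$ is locally constant. Its level sets are therefore pairwise disjoint open sets with boundaries in $\bd O \subseteq \Gamma'$. By Proposition \ref{chambers}, $\chi$ takes only finitely many values. We put $N := 2\max|\chi|$.

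  Now let $x$ and $y_0, \dots, y_l$ be as in the statement. The condition on $x$ is open, so we may assume that $\Gamma_x$ is finite. Then $\rho(x,\cdot)$ has finitely many zeros, and it changes sign at $l$ or more of them. Choose $w>0$ smaller than the distance between any two zeros; then $(x,w) \in O$. Outside the disjoint intervals $[b-w,b]$, where $b$ is a zero, the two coordinates of the path have the same sign. As $s$ passes through $[b-w,b]$, there are three possibilities.
  \begin{itemize}
  \item If the sign of $\rho(x,\cdot)$ does not change at $b$, the path stays in one closed quadrant.
  \item If it changes from $-$ to $+$, the path runs through the quadrants $(-,-)$, $(-,+)$, $(+,+)$ in this order.
  \item If it changes from $+$ to $-$, the path runs through the quadrants $(+,+)$, $(+,-)$, $(-,-)$ in this order.
  \end{itemize}
  Each change of sign thus contributes a clockwise half turn. Hence $l \le 2|\chi(x,w)| \le N$.
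\end{proof}

\section{Separable pairs} \label{pairs}

Proposition \ref{projection} describes projections only approximately. We therefore pass to a notion that is insensitive to small errors.

\begin{df}
  A pair $(U,V)$ of disjoint open subsets of $\RR^n$ is \textbf{separable} if there are $p \in \NN$ and a walled set $W \subseteq \RR^p \times \RR^n$ such that, for all compact $P \subseteq U$ and $Q \subseteq V$, there is a $t \in \RR^p$ with
  \[ \{t\} \times P \subseteq \ir W \quad\text{and}\quad (\{t\} \times Q) \cap \cl W = \emptyset. \]
  We then say that $W$ \textbf{separates} $(U,V)$. A continuous function $h:\RR^n \into \RR$ is \textbf{separable} if the pair $(\{h<0\},\{h>0\})$ is.
\end{df}

For given $P$ and $Q$, the set of all such $t$ is open.

\begin{nrmks} \label{pair_rmks}
  (1) If $U$ is open and walled and $V$ is open and disjoint from $U$, then $(U,V)$ is separable, with $p=0$.

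  (2) If $(U,V)$ is separable, then so are $(V,U)$ and the preimage of $(U,V)$ under any linear surjection.

  (3) If $W_i$ separates $(U_i,V_i)$ for $i=1,2$, then the set of all $(t_1,t_2,x)$ with $(t_1,x) \in W_1$ and $(t_2,x) \in W_2$ separates $(U_1 \cap U_2, V_1 \cup V_2)$. Indeed, a compact subset of $V_1 \cup V_2$ is the union of a compact subset of $V_1$ and a compact subset of $V_2$.

  (4) Let $(U,V)$ be a separable pair in $\RR^{q+n}$, and let $U',V' \subseteq \RR^n$ be disjoint and open. Assume that for all compact $P \subseteq U'$ and $Q \subseteq V'$, there is an $a \in \RR^q$ with $P \subseteq U_a$ and $Q \subseteq V_a$. Then $(U',V')$ is separable: use the same $W$, with $(t,a)$ as the parameter.
\end{nrmks}

\begin{lemma} \label{pair_projection}
  Let $(U,V)$ be a separable pair in $\RR^{n+k}$, and let $V' \subseteq \RR^n$ be open with $V' \times \RR^k \subseteq V$. Then $(\Pi_n(U),V')$ is separable.
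\end{lemma}

\begin{proof}
  We may assume that $k \ge 1$. Let $W$ separate $(U,V)$. The set
  \[ K := \left\{(t,a,x,u) \in \RR^{p+1+n} \times [-1,1]^k:\ (t,x,(1+a^2)u) \in \cl W\right\} \]
  is closed and walled. Let $K^*$ be given by Proposition \ref{projection}, applied to the coordinates $u$. We show that $K^*$ separates $(\Pi_n(U),V')$, with $(t,a,w)$ as the parameter.

  Let $P \subseteq \Pi_n(U)$ and $Q \subseteq V'$ be compact, and choose compact neighbourhoods $P_1 \subseteq \Pi_n(U)$ of $P$ and $Q_1 \subseteq V'$ of $Q$. Cover $P_1$ by the projections of finitely many boxes with closures in $U$. This gives a compact set $P_2 \subseteq U$ and an $\eta>0$ such that $(P_2)_x$ contains a closed cube of side $\eta$ for every $x \in P_1$. Choose $R>1$ with $P_2 \subseteq \RR^n \times [-R,R]^k$, and put $Q_2 := Q_1 \times [-2R,2R]^k \subseteq V$.

  Let $t$ range over the nonempty open set of parameters that serve for $P_2$ and $Q_2$, let $R < 1+a^2 < 2R$, and let $w \in (0,\eta/2R)^k$. Then $K_{(t,a,x)}$ contains a closed cube of side $\eta/2R$ if $x \in P_1$, and it is empty if $x \in Q_1$. So $(t,a,x,w) \in K^*$ for $x \in P_1$, and $(t,a,x,w) \notin K^*$ for $x \in Q_1$. As $(t,a,w)$ ranges over a nonempty open set and $P_1$ and $Q_1$ are neighbourhoods of $P$ and $Q$, the lemma follows.
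\end{proof}

\begin{cor} \label{systems}
  Let $h_1, \dots, h_r:\RR^{n+k} \into \RR$ be separable, and put
  \[ U := \Pi_n(\{h_1<0, \dots, h_r<0\}), \qquad V := \RR^n \setminus \Pi_n(\{h_1 \le 0, \dots, h_r \le 0\}). \]
  If $V$ is open, then $(U,V)$ is separable.
\end{cor}

\begin{proof}
  Combine Remark \ref{pair_rmks}(3) with Lemma \ref{pair_projection}.
\end{proof}

In each application of this corollary, the inequalities $h_i \le 0$ bound the last $k$ variables locally uniformly in the first $n$. This ensures that $V$ is open.

\begin{df}
  We let $\F$ be the set of all continuous functions $f:\RR^n \into \RR$, for $n \in \NN$, such that $(x,y) \mapsto f(x)-y$ is separable. We let $\D$ be the collection of all sets $\Pi_n(f^{-1}(0))$ with $f \in \F$.
\end{df}

By Remark \ref{pair_rmks}(1), $\F$ contains all continuous semialgebraic functions. By Remark \ref{pair_rmks}(4), applied to the fiber $y=0$, every $f \in \F$ is separable.

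\begin{prop} \label{closure}
  \begin{enumerate}
  \item $\F$ is closed under composition.
  \item If $A \in \D$ is nonempty, then $d_A \in \F$.
  \item If $A \subseteq \RR^{n+1}$ belongs to $\D$, then the number of components of $A_x$ is bounded as $x$ ranges over $\RR^n$.
  \end{enumerate}
\end{prop}

\begin{proof}
  (1) Let $f:\RR^k \into \RR$ and $g_1, \dots, g_k:\RR^n \into \RR$ belong to $\F$, and put $g := (g_1, \dots, g_k)$. By Remark \ref{pair_rmks}(2), the functions
  \[ f(u)-y, \qquad g_i(x)-(u_i+\epsilon), \qquad (u_i-\epsilon)-g_i(x) \]
  of $(\epsilon,x,y,u)$ are separable. Eliminating $u$ by Corollary \ref{systems}, we get a separable pair $(U,V)$ in the variables $(\epsilon,x,y)$. For every $\epsilon>0$, the fiber $U_\epsilon$ contains $\{y>f(g(x))\}$. Also $V_0 = \{y<f(g(x))\}$, and since $V$ is open, every compact subset of $V_0$ is contained in $V_\epsilon$ for small $\epsilon>0$. So $f \circ g \in \F$ by Remark \ref{pair_rmks}(4).

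  (2) Let $A = \Pi_n(f^{-1}(0))$ with $f \in \F$. By (1), the functions
  \[ |u|-R, \qquad |f(u)|-\epsilon, \qquad |x-\Pi_n(u)|-y \]
  of $(\epsilon,R,x,y,u)$ belong to $\F$. Eliminating $u$ gives a separable pair $(U,V)$. Let $P \subseteq \{y>d_A(x)\}$ and $Q \subseteq \{y<d_A(x)\}$ be compact. The set $P$ is covered by finitely many of the open sets $\{(x,y):\ |x-\Pi_n(u)|<y\}$ with $f(u)=0$. So there is an $R$ such that $P \subseteq U_{(\epsilon,R)}$ for all $\epsilon>0$. Since $Q \subseteq V_{(0,R)}$, we have $Q \subseteq V_{(\epsilon,R)}$ for small $\epsilon>0$. Again, Remark \ref{pair_rmks}(4) applies.

  (3) Write $A = \{(x,y):\ f(x,y,u)=0 \text{ for some } u\}$ with $f \in \F$. Let $(U,V)$ be the separable pair obtained by eliminating $u$ from $|u|-R$ and $|f(x,y,u)|-\epsilon$. Let $W$ separate $(U,V)$, and let $N$ be given by Proposition \ref{uniform} for $W$, with $y$ as the last coordinate.

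  Suppose that $y_0 < \cdots < y_l$ lie alternately inside and outside $A_x$. Choosing first $R$ large and then $\epsilon>0$ small, we arrange that the points $(\epsilon,R,x,y_i)$ lie alternately in $U$ and in $V$. Finite sets are compact, so for some $t$ the points $(t,\epsilon,R,x,y_i)$ lie alternately in $\ir W$ and outside $\cl W$. Hence $l \le N$, and $A_x$ has at most $N+1$ components.
\end{proof}

It remains to connect $\F$ with the given manifolds. We use the degree modulo $2$ for topological manifolds; see Dold \cite[Chapter VIII]{dold}, with coefficients in $\ZZ/2\ZZ$. If $O$ is an open subset of a manifold of dimension $m$, $\pi:O \into \RR^m$ is continuous and $\pi^{-1}(v)$ is compact, then $\deg(\pi,O,v) \in \ZZ/2\ZZ$ is defined and has the following properties.
\begin{itemize}
\item It depends only on the restriction of $\pi$ to a neighbourhood of $\pi^{-1}(v)$.
\item It is constant as $v$ ranges over a connected open set over which $\pi$ is proper.
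\item It is $0$ if $\pi^{-1}(v)$ is empty, and it is $1$ if $\pi^{-1}(v)$ is a single point at which $\pi$ is a local homeomorphism.
\end{itemize}

\begin{prop} \label{manifold_distance}
  Let $\M \subseteq \E$ be a stratified family. Then $d_M \in \F$ for every $M \in \M$.
\end{prop}

\begin{proof}
  Let $M \subseteq \RR^n$ have dimension $m$, and let $\pi:\RR^n \into \RR^m$ be a coordinate projection. Write $B(a,r) := \{u:\ |u-a|<r\}$ and $\Omega := \RR^n \times (0,\infty) \times \RR^m$, and put
  \[ \Sigma := \big\{(a,r,v) \in \Omega:\ v \in \pi\big(\cl M \cap \bd B(a,r)\big) \cup \pi\big(\fr M \cap \cl B(a,r)\big)\big\}. \]
  This set is closed in $\Omega$, and it belongs to $\E$ because $M$ and $\fr M$ do. Since $\M$ is stratified, Lemma \ref{manifolds} shows that for generic $v$, the set $\pi^{-1}(v)$ is disjoint from $\fr M$ and meets $M$ in finitely many points. For such $v$ and any $a$, only finitely many $r$ satisfy $(a,r,v) \in \Sigma$. Hence $\Sigma$ is thin.

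  Let $(a,r,v) \in \Omega \setminus \Sigma$. By compactness, there is an $\eta>0$ such that $\pi^{-1}(B(v,\eta))$ contains no $u \in \cl M$ with $r-\eta \le |u-a| \le r+\eta$, and no $u \in \fr M$ with $|u-a| \le r+\eta$. So the restriction of $\pi$ to $M \cap B(a,r)$ is proper over $B(v,\eta)$, and the part of $M \cap B(a,r)$ lying over $B(v,\eta)$ is unaffected by small changes of $a$ and $r$. Thus $\deg(\pi,M \cap B(a,r),v)$ is defined and locally constant on $\Omega \setminus \Sigma$. The set $W_\pi$ on which it equals $1$ is open, with wall $\Sigma \cup \bd \Omega$.

  Let $W$ be the union of the finitely many sets $W_\pi$, and consider the open walled set
  \[ U := \{(x,y,a,r,v):\ (a,r,v) \in W \text{ and } |x-a|+r<y\}. \]
  We claim that $\Pi_{n+1}(U) = \{y>d_M(x)\}$. If $(a,r,v) \in W$, then $M$ meets $B(a,r)$, which gives one inclusion. Conversely, let $y>d_M(x)$. By Lemma \ref{manifolds}(3), there is an $a \in M$ with $|x-a|<y$ at which some coordinate projection $\pi:M \into \RR^m$ is a local homeomorphism. For small $r>0$, the set $\cl B(a,r)$ is disjoint from $\fr M$, and $a$ is its only point in $M \cap \pi^{-1}(\pi(a))$. Then $(a,r,\pi(a)) \in W_\pi$, and the claim follows.

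  In particular, the open set $V := \{(x,y,a,r,v):\ y<d_M(x)\}$ is disjoint from $U$. So $(U,V)$ is separable, and $d_M \in \F$ by Lemma \ref{pair_projection}.
\end{proof}

\section{Cell decomposition} \label{cells}

We show here that $\D$ is closed under complements.

By Proposition \ref{closure}(1), $\F$ is closed under sums, products and substitutions of variables. Every semialgebraic set is the projection of an algebraic set. It follows that $\D$ is a positive structure. It satisfies (F) by Proposition \ref{closure}(3), so Lemmas \ref{fibers} and \ref{nowhere_dense} also hold with $\D$ in place of $\E$. Moreover, for nonempty $A \subseteq \RR^n$ in $\D$, the sets
\[ \cl A = \{d_A=0\} \quad\text{and}\quad \RR^n \setminus \cl A = \{x:\ z\,d_A(x)=1 \text{ for some } z\} \]
belong to $\D$ by Proposition \ref{closure}(2).

Let $\B$ be the collection of all boolean combinations of closed sets in $\D$. By the above, $\B \subseteq \D$. If $C \in \B$ and $A \in \D$ is a relatively closed subset of $C$, then $A = C \cap \cl A \in \B$.

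We define \textbf{cells} and \textbf{decompositions} of $\RR^n$ by the usual recursion \cite[Chapter 3]{vdd:tame}, using continuous functions whose graphs belong to $\D$. If $f$ is such a function on $C \in \B$, then $\{y \le f(x)\}$ and $\{y \ge f(x)\}$ are relatively closed subsets of $C \times \RR$ that belong to $\D$. By induction, every cell therefore belongs to $\B$. The usual formulas show that every cell $C \subseteq \RR^n$ is homeomorphic to some $\RR^d$ by a map with graph in $\D$, where $d<n$ unless $C$ is open. This homeomorphism and its inverse preserve membership in $\B$.

\begin{prop} \label{decomposition}
  For any finitely many subsets of $\,\RR^n$ in $\B$, there is a decomposition of $\,\RR^n$ compatible with each of them.
\end{prop}

\begin{proof}
  The case $n=0$ is trivial. We assume the proposition in dimensions at most $n$ and consider sets $Z_1, \dots, Z_r \subseteq \RR^{n+1}$ in $\B$, which we may take to be closed.

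  Call a set $C \subseteq \RR^n$ in $\B$ \textit{good} if there are continuous functions $f_1 < \cdots < f_k$ on $C$, with graphs in $\D$, such that each $Z_i \cap (C \times \RR)$ is a union of some of these graphs and some of the bands into which they divide $C \times \RR$. Subsets of good sets are good if they belong to $\B$. By the inductive hypothesis, it therefore suffices to cover $\RR^n$ by finitely many good sets.

  A cell $C \subseteq \RR^n$ that is not open is a finite union of good sets: identify $C$ with $\RR^d$, where $d<n$, and apply the inductive hypothesis in $\RR^{d+1}$. So it is enough to find a decomposition of $\RR^n$ whose open cells are finite unions of good sets.

  The set $\Gamma := \bd Z_1 \cup \cdots \cup \bd Z_r$ is closed and nowhere dense, and it belongs to $\D$. For $\delta>0$, let $G_\delta$ be the set of all $x \in \RR^n$ such that $\Gamma_x$ contains two distinct points at distance less than $\delta$, or a point of absolute value greater than $1/\delta$. These sets increase with $\delta$. The sets
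  \[ G := \{(\delta,x):\ \delta>0,\ x \in G_\delta\} \quad\text{and}\quad Y := (\cl G)_0 \]
  belong to $\D$. The set $Y$ is closed, and $x \notin Y$ if and only if some neighbourhood of $x$ is disjoint from some $G_\delta$.

  We claim that $Y$ is nowhere dense. Let $U$ be a box. For generic $x$, the fiber $\Gamma_x$ is finite, so $x \notin G_{1/j}$ for some $j$. By Baire's theorem, there are a $j$ and a box $U' \subseteq U$ in which the complement of $G_{1/j}$ is dense. By Lemma \ref{nowhere_dense} for $\D$, some box in $U'$ is disjoint from $G_{1/j}$, and hence from $Y$. This proves the claim.

  For $x \notin Y$, the fiber $\Gamma_x$ is finite. By Proposition \ref{closure}(3), it has at most $N$ points, with $N$ independent of $x$. Since $\Gamma$ is closed, the definition of $Y$ also gives the following:
  \begin{itemize}
  \item[($*$)] if $x_\nu \to x \notin Y$ and $y^\nu_1 < \cdots < y^\nu_k$ belong to $\Gamma_{x_\nu}$, then along a subsequence, $y^\nu_1, \dots, y^\nu_k$ converge to $k$ distinct points of $\Gamma_x$.
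  \end{itemize}
  Let $A_k \in \D$ be the set of all $x$ such that $\Gamma_x$ has at least $k$ points. By ($*$), we have $A_k \setminus Y = \cl A_k \setminus Y$.

  Take a decomposition of $\RR^n$ compatible with $Y, \cl A_1, \dots, \cl A_N$, and let $C$ be one of its open cells. Then $C \cap Y = \emptyset$, and $\Gamma_x$ has the same number $k$ of points for all $x \in C$. Denote them by $f_1(x) < \cdots < f_k(x)$. The functions $f_j$ are continuous by ($*$), and
  \[ \gr f_j = \{(x,y_j):\ x \in C,\ y_1 < \cdots < y_k \text{ and } y_1, \dots, y_k \in \Gamma_x\} \in \D. \]
  Each of the corresponding bands is connected and disjoint from $\bd Z_i$, so it is contained in $Z_i$ or disjoint from it. Finally, the sets $\{x \in C:\ (x,f_j(x)) \in Z_i\}$ belong to $\D$ and are closed in $C$, so they belong to $\B$. They generate a finite partition of $C$ into good sets.
\end{proof}

\begin{cor} \label{structure}
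  $\D$ is an o-minimal structure on the real field.
\end{cor}

\begin{proof}
  Let $A \in \D$, and write $A = \Pi_n(Z)$ with $Z \in \D$ closed. A decomposition compatible with $Z$ projects to a decomposition of $\RR^n$ compatible with $A$. So $\RR^n \setminus A$ is a finite union of cells and belongs to $\D$. Thus the positive structure $\D$ is closed under complements, and it is o-minimal by Proposition \ref{closure}(3).
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
  Take $\E := \E(\M)$, and let $M \in \M$. The closed set $\fr M$ is a union of members $N_1, \dots, N_r$ of $\M$, so
  \[ M = \{x:\ d_M(x)=0,\ d_{N_1}(x) \ne 0, \dots, d_{N_r}(x) \ne 0\}. \]
  Hence $M \in \D$ by Proposition \ref{manifold_distance}. By Corollary \ref{structure}, every set definable in $\RR_\M$ belongs to $\D$, and $\RR_\M$ is o-minimal.
\end{proof}

\section{Conclusion} \label{conclusion}

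We finish with the description of the definable sets, the two corollaries and the example announced in the introduction. For pfaffian functions, a description by means of limits is due to Gabrielov \cite{gab:rel}.

We use the following consequence of the Marker--Steinhorn theorem \cite{mst}; see \cite[Theorem 3.1]{vdd:limits} and \cite[Theorem 1]{ls:limits}. In an o-minimal expansion of the real field, the Hausdorff limit of a sequence of compact sets of dimension at most $d$, all taken from one definable family, is definable and has dimension at most $d$. By stereographic projection, this applies to limits in the sense of our conventions.

\begin{proof}[Proof of part (2) of the Main Theorem]
  In this proof, ``definable'' refers to $\RR_\M$. Let $\LL$ be the collection of all projections of limits over $\M$. By the result just quoted, every set in $\LL$ is definable.

  Closed semialgebraic sets are limits over $\M$, and limits over $\M$ are closed under finite unions, products and permutations of coordinates. They are also closed under intersections. Indeed, if $A_i \to Z$ and $A'_i \to Z'$, then
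  \[ \{x:\ |x-a| \le \epsilon_i \text{ and } |x-a'| \le \epsilon_i \text{ for some } a \in A_i,\ a' \in A'_i\} \]
  converges to $Z \cap Z'$, provided that $\epsilon_i \to 0$ slowly enough. Hence $\LL$ is a positive structure. \medskip

  \noindent\textbf{Claim:} Every nonempty, nowhere dense definable set $X \subseteq \RR^n$ is contained in a nowhere dense limit over $\M$. \medskip

  By the proof of part (1), we have $X \in \D$, so $d_X \in \F$. Let $W$ separate $(\{y>d_X(x)\},\{y<d_X(x)\})$, and let $\Gamma \in \E(\M)$ be a wall of $W$. Given $j \ge 1$, put $P := \cl X \cap [-j,j]^n$. Choose a finite set $Q$, disjoint from $\cl X$, such that every point of $P$ is within distance $1/j$ of $Q$. Consider the set of all $(t,y)$ such that $(t,x,y) \in \ir W$ for all $x \in P$ and $(t,x,y) \notin \cl W$ for all $x \in Q$. This set is open, and it is nonempty, as one sees by taking $y>0$ small. By Lemma \ref{fibers}, it contains a point $(t,y)$ for which $A_j := \{x:\ (t,x,y) \in \Gamma\}$ is thin.

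  Every segment from $P$ to $Q$ meets $A_j$, so every point of $P$ is within distance $1/j$ of $A_j$. The limit of a convergent subsequence of $(A_j)$ therefore contains $X$. It has dimension less than $n$, because each $\cl A_j$ does. The claim is proved.

  We now show by induction on the ambient dimension that every definable set belongs to $\LL$. Assume this in dimensions at most $n$. By cell decomposition, it suffices to treat the graph of a definable continuous function $f$ on a definable cell $C \subseteq \RR^n$. If $C$ is not open, some coordinate projection $\pi:\RR^n \into \RR^d$ with $d<n$ is injective on $C$. Then
  \[ \gr f = \{(x,y):\ x \in C,\ (\pi(x),y) \in G\} \]
  for a definable set $G \subseteq \RR^{d+1}$, and $C,G \in \LL$ by the inductive hypothesis.

  If $C$ is open, the claim gives a nowhere dense limit $Z \supseteq \gr f$. After subdividing $C$ and using the previous case, we may assume that there are $i \le k$ such that, for all $x \in C$, the fiber $Z_x$ has exactly $k$ points and $f(x)$ is the $i$-th one. Then
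  \[ \gr f = \{(x,y_i):\ x \in C,\ y_1 < \cdots < y_k \text{ and } y_1, \dots, y_k \in Z_x\} \in \LL. \qedhere \]
\end{proof}

\begin{proof}[Proofs of Corollaries 1 and 2]
  In Corollary 1, it is clear that (1) implies (2) and that (2) implies (3). Assume (3), and let $\M$ be the family of the graphs of the given functions. Every set in $\E(\M)$ is existentially definable in $\R$, so (F) holds, and (1) follows from the Main Theorem.

  In Corollary 2, the condition is clearly necessary. For the converse, let $\M$ be the stratified family of all cells definable in at least one $\R_i$. Every set in $\E(\M)$ is a finite union of projections of sets $A_1 \cap \cdots \cap A_k$, with $A_i$ definable in $\R_i$. So (F) holds, and $\RR_\M$ is a common o-minimal expansion.
\end{proof}

The Main Theorem fails for manifolds without the condition on frontiers, and it fails for closed sets that are not manifolds.

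\begin{expl} \label{counterexample}
  For $k \ge 2$, let $D_k \subseteq \RR^2$ be the closed square with center $(1/k,e^{-k})$ and side $e^{-2k}$. Put
  \[ M := \RR^2 \setminus \Big(\{0\} \cup \bigcup_k D_k\Big). \]
  This open set is a manifold. Its complement has infinitely many components, so $\RR_{\{M\}}$ is not o-minimal. We show that $\E(\{M\})$ nevertheless satisfies (F).

  A subset of $\RR$ in $\E(\{M\})$ is a finite union of sets
  \[ E = \{y:\ (y,x_1, \dots, x_m) \in S \text{ for some } x_1, \dots, x_m \in M\} \]
  with $S$ semialgebraic. Suppose that $E$ is infinite; after a semialgebraic change of variable, we may assume that it is bounded. Choose points $y^\nu \in E \setminus \{b\}$ that tend to some $b \in \RR$, with witnesses $x^\nu_1, \dots, x^\nu_m \in M$. Passing to a subsequence, we find $I \subseteq \{1, \dots, m\}$ and $\eta>0$ such that $x_i^\nu \to 0$ for $i \in I$ and $|x_i^\nu| \ge \eta$ for $i \notin I$.

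  The set $M \cap \{|x| \ge \eta\}$ is semialgebraic. By semialgebraic choice, there is therefore a semialgebraic arc in $S$ along which $y \ne b$ and $y \to b$, $x_i \ne 0$ and $x_i \to 0$ for $i \in I$, and $x_i \in M$ for $i \notin I$. A semialgebraic arc tending to $0$ in $\RR^2$ ultimately avoids $\bigcup_k D_k$, because on this union the second coordinate is positive and, near $0$, smaller than any given power of the first. So ultimately all $x_i$ lie in $M$, and $E$ contains an interval.

  The same argument, without the condition $x_i \ne 0$, applies to the closed set $\cl M$ in place of $M$.
\end{expl}

\end{document}
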